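\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fn}{\mathfrak n}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\capa}{cap}

\begin{document}
\title[Restriction of complementary series]{Restriction to arbitrary closed subgroups of complementary series of rank one Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

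\begin{abstract}
We find the branching law of every complementary series $\pi_{\sigma,\mu}$ of a linear simple Lie group of real rank one under every closed subgroup $\Gamma$. If $\Gamma$ is non-elementary with critical exponent $\delta$, the restriction is the sum of a square integrable representation, which we identify, and finitely many irreducible non-tempered representations with parameters $\mu+j<\delta/2$. For a Zariski dense discrete subgroup there is exactly one such summand if $2\mu<\delta$ and none otherwise, and a capacity condition on the conical limit set decides whether the restriction is irreducible. The proof uses transfer operators of free subsemigroups of $\Gamma$ and a Hardy type inequality.
\end{abstract}
\maketitle

\section{Introduction}

The starting point of this paper is the main theorem of Speh and Zhang \cite{SZ}. Let $(\pi_\mu,H)$, $\mu<\rho_H$, be a spherical complementary series of $H=SO_0(n,1;\mathbb F)$, $\mathbb F=\mathbb R,\mathbb C,\mathbb H$, and let $H_1=SO_0(n-1,1;\mathbb F)$. They prove that $(\pi_{\mu+2j},H_1)$ is a direct summand of $\pi_\mu|_{H_1}$ whenever $j\ge0$ and $\mu+2j<\rho_{H_1}$. The case $j=0$ is due to Speh--Venkataramana \cite{SV} and Zhang \cite{Z}.

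The projections onto these summands were realized as differential operators in \cite{SZ,KS} for $\mathbb F=\mathbb R$, and by M\"ollers--{\O}rsted--Zhang \cite{MOZ} in general; see also \cite{FW}. For $\mathbb F=\mathbb R$ the full branching law under symmetric subgroups was found by M\"ollers--Oshima \cite{MO}, and Weiske \cite{We} treated the complementary series on differential forms. For discrete subgroups, Cowling and Steger \cite{CS} proved that complementary series stay irreducible on lattices.

\medskip
In the present paper $H$ is any connected linear simple Lie group of real rank one, $\pi_{\sigma,\mu}$ is any complementary series, spherical or not, and $H_1$ is replaced by an \emph{arbitrary closed subgroup} $\Gamma$. We determine the whole restriction. The bound $\rho_{H_1}$ of Speh and Zhang is replaced by $\delta/2$, where $\delta$ is the critical exponent of $\Gamma$. The precise statement is Theorem \ref{main}; the elementary subgroups are covered by Proposition \ref{elem}.

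The central case is that of a Zariski dense discrete subgroup. Suppose for simplicity that it is torsion free. Then
\[
\pi_{\sigma,\mu}|_\Gamma\cong
\begin{cases}
\infty\cdot\ell^2(\Gamma)&\text{if }\delta\le2\mu,\\
\tau\oplus\infty\cdot\ell^2(\Gamma)&\text{if }\delta>2\mu\text{ and }L_c\text{ is not $\mu$-thick},\\
\tau&\text{if }L_c\text{ is $\mu$-thick}.
\end{cases}
\]
Here $\tau$ is irreducible and non-tempered, and $L_c$ is the conical limit set. It is called $\mu$-thick if in every ball it has at least a fixed fraction of the Riesz $2\mu$-capacity of the ball. No finiteness condition is imposed on $\Gamma$. If instead $\Gamma$ is Zariski dense in $SO_0(n-1,1)\subset SO_0(n,1)$, $n\ge3$, we obtain
\[
\pi_\mu|_\Gamma\cong\infty\cdot\ell^2(\Gamma)\oplus\bigoplus_{j\ge0,\ \mu+j<\delta/2}\tau_{\mu+j}
\]
with irreducible, pairwise inequivalent $\tau_{\mu+j}$.

\medskip
We restrict along $\Gamma\subset H_1\subset H$, where $H_1$ is now essentially the Zariski closure of $\Gamma$. The step from $H$ to $H_1$ uses Taylor expansion along a subsphere. This way of producing discrete summands goes back to Neretin--Olshanski \cite{NO} and to \cite{SV,Z,SZ}.

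For the step from $H_1$ to $\Gamma$ a different idea is needed. When $\delta>2\mu$ we choose, as Bishop and Jones \cite{BJ} do, a free subsemigroup of $\Gamma$ with large growth. An average over its generators is close to an operator of finite rank, in the spirit of Bader--Muchnik \cite{BM}, and has an eigenvalue which cannot occur in a tempered representation. The main point is that the orthogonal complement of any invariant subspace containing one eigenvector is square integrable. Irreducibility and uniqueness of $\tau$ follow together. The case $\delta\le2\mu$, including equality, is settled by a cut-off controlled by the Patterson--Sullivan measure.

In the last section we realize $\tau$ on measures carried by $L_c$ and compute the multiplicity of $\ell^2(\Gamma)$. We use methods familiar from Sobolev spaces: atomic decompositions \cite{FJ}, smooth truncation, and the instability of capacity behind the work of Hedberg and Polking on sets of uniqueness; see \cite{AH}. The link between critical exponents and the decay of restricted complementary series is well known; see \cite{Sh}. Boucher \cite{Bo} and Boyer--Picaud \cite{BP} construct analogues of the spherical complementary series for hyperbolic groups from the Patterson--Sullivan measure, and prove their irreducibility. These are the closest precursors of the representations $\tau$.

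\section{Complementary series of groups of real rank one}

We fix notation and recall some standard facts. By a \emph{rank one group} we mean a closed linear group $H$ with a connected simple normal subgroup $H^+$ of real rank one such that $H/H^+$ is compact. Let $K$ be a maximal compact subgroup, $X=H/K$ the symmetric space with base point $o$, and $S$ its boundary with the visual metric. Let $0,\infty\in S$ be the ends of a geodesic through $o$. The stabilizer of $\zeta\in S$ is $P_\zeta$, and $P=P_\infty=MAN$. We write $A=\{a_r\}_{r>0}$, where the eigenvalues of $\operatorname{Ad}(a_r)$ on $\fn$ lie in $\{r,r^2\}$ and have product $r^{2\rho}$, and we normalize $d(o,a_ro)=|\log r|$.

Identify $S\setminus\{\infty\}$ with $N$, and $X$ with $NA$, writing $x=(n,r)=na_r$. The volume on $X$ is $r^{-2\rho-1}dn\,dr$. Let $|y^{-1}z|$ be the Kor\'anyi metric on $N$. Its balls $B(n,r)=xB(0,1)$ have measure proportional to $r^{2\rho}$, and
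\begin{equation}\label{dist}
e^{d(x,x')}\asymp (r+r'+|n^{-1}n'|)^2/(rr').
\end{equation}

Let $(\sigma,V)$ be a finite dimensional unitary representation of $M$ and $\mu\in\mathbb R$. The principal series $\pi=\pi_{\sigma,\mu}$ acts on the space $I=I_{\sigma,\mu}$ of smooth sections of a bundle over $S$. On $N$ these are $V$-valued functions of size $O((1+|y|)^{-2\mu})$, and
\[
\pi(x)f(y)=r^{-\mu}f(x^{-1}y),\qquad x=(n,r).
\]
This is the parametrization of \cite{SZ}. The pairing $(f,g)=\int_N\la f(y),g(y)\ra dy$ of $I_{\sigma,\mu}$ with $I_{\sigma,2\rho-\mu}$ is invariant, and $\pi_{\sigma,\rho}$ is unitary on the space $L^2(S)$ of square integrable sections.

We call $\pi$ a \emph{complementary series} if $0<\mu<\rho$ and $I$ has a continuous invariant inner product $\la\cdot,\cdot\ra$. We assume this from now on, denote the completion by $\cC$, and put
\[
s=\rho-\mu,\qquad l=\lfloor s\rfloor+1 .
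\]
By the Langlands classification, $I|_{H^+}$ is a sum of irreducible principal series, and $\pi$ is irreducible if $\sigma$ is. By the Casselman--Wallach theorem, $\la f,g\ra=(f,\Lambda g)$ with a topological isomorphism $\Lambda:I_{\sigma,\mu}\to I_{\sigma,2\rho-\mu}$, the Knapp--Stein operator; see \cite{KnSt,Wa}. By invariance the kernel of $\Lambda^{-1}$ is smooth off the diagonal of $S\times S$, and
\[
\Lambda^{-1}g(y)=\int_N\mathsf k(z^{-1}y)g(z)\,dz
\]
with $\mathsf k$ homogeneous of degree $-2\mu$, hence locally integrable. Thus $|(f,g)|^2\le\|f\|^2(\Lambda^{-1}g,g)\le C\|f\|^2\|g\|_{L^2(S)}^2$, and $\cC$ embeds continuously in $L^2(S)$.

Fix $m\ge1$ such that $\Lambda$ is bounded from $C^m$ to $C^0$. Then all $C^m$ sections $v$ lie in $\cC$, and for $f\in\cC$
\begin{equation}\label{coef}
|\la f,\pi(x)v\ra|\le C\|v\|_{C^m}\,r^\mu\int_N|f(xy)|(1+|y|)^{-2\rho-2s}dy .
\end{equation}
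Fix also $\varphi\in C_c^\infty(B(0,1))$ with $\varphi\ge0$ and $\int\varphi=1$. For $c\in V$ and a real left invariant differential operator $D$ on $N$, homogeneous of degree $j$, put $v_{D,c}=\Lambda^{-1}(D^t\varphi\cdot c)$. Then
\begin{gather}
\la f,\pi(x)v_{D,c}\ra=r^{\mu+j}\int_N\la (Df)(xy),c\ra\varphi(y)\,dy,\label{moll}\\
|\la\pi(x')v_{D,c},\pi(x)v_{D,c}\ra|\le C(rr')^{\mu+j}(r+r'+|n^{-1}n'|)^{-2\mu-2j}.\label{gram}
\end{gather}
For $r\le r'$ the second formula follows from the first, because $Dv_{D,c}(y)=O((1+|y|)^{-2\mu-2j})$ by the homogeneity of $\mathsf k$.

\medskip
A closed subgroup $\Gamma\subset H$ is \emph{elementary} if it has a finite orbit in $X\cup S$. For non-elementary $\Gamma$ we define the \emph{hull} $H_1$ as the union of those connected components of the Zariski closure of $\Gamma$ in $H$ which meet $\Gamma$. We say that $\Gamma$ is \emph{Zariski dense} if $H_1=H$.

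The solvable radical of $H_1$ is compact, since otherwise it would fix exactly one or two points of $S$, and $\Gamma$ would permute them. So $H_1$ is a rank one group. After conjugation it is stable under the Cartan involution and contains $A$. Then $Y=H_1o$ is totally geodesic, and we use the notation $S_1,K_1,M_1,N_1,\rho_1$. The Lie algebra of $\Gamma$ is an ideal in that of $H_1$. Hence either $\Gamma=H_1$, or the kernel $\Gamma_0$ of the action of $\Gamma$ on $Y$ is compact and open in $\Gamma$, and $\Gamma/\Gamma_0$ is a discrete group of isometries of $Y$. In both cases $\Gamma$ is unimodular. Its \emph{critical exponent} is
\[
\delta=\inf\Big\{\alpha:\int_\Gamma e^{-\alpha d(o,\gamma o)}d\gamma<\infty\Big\}\le2\rho_1 .
\]

Let $I^j_\zeta$ consist of the $f\in I$ which are $O(\operatorname{dist}(\cdot,\zeta)^j)$. The finite dimensional $P_\zeta$-modules $J_\zeta=I/I_\zeta^l$ form a vector bundle over $S$, and we call their elements \emph{jets}. The element $a_r$ acts semisimply on $J_\infty$, with eigenvalue $r^{\mu+j}$ on $I^j_\infty/I^{j+1}_\infty$, $0\le j\le s$.

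\begin{lemma}\label{jets}
\begin{enumerate}
\item A $P_\zeta$-submodule of $J_\zeta$ which maps onto $I/I^1_\zeta$ equals $J_\zeta$.
\item Let $\Gamma$ be Zariski dense, $b\in H$, and let $c\in V$ be $M$-cyclic. View $c$ as a constant function on $N$. Then the jets at $\zeta$ of the sections $\pi(\gamma b)c$, where $\gamma\in\Gamma$ and $\gamma b\infty\ne\zeta$, span $J_\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may take $\zeta=\infty$. If the submodule is proper, $J_\infty$ has an irreducible $P\cap H^+$-quotient on which $N$ acts trivially and $a_r$ acts by $r^{\mu+j}$ with $1\le j\le s$. Frobenius reciprocity gives a non-zero $H^+$-map $I\to I_{\sigma',\mu+j}$. Since $\mu<\mu+j\le\rho$, this contradicts the uniqueness of Langlands parameters.

(2) The set $\cO=\{h\in H:h\infty\ne\zeta\}$ is a Bruhat cell $P_\zeta h_0N$. Let $\ell\in J_\zeta^*$ annihilate the given jets. The function $h\mapsto\ell(\pi(h)c)$ is real analytic on $\cO$. Its zero set is semialgebraic, since $c$ is $N$-invariant and the representation of $P_\zeta$ on $J_\zeta$ is semialgebraic up to a positive character. The zero set contains $\Gamma b\cap\cO$, so by Zariski density it has interior points in every component of $H$.

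If $\dim S\ge2$, each component of $H$ meets $\cO$ in a connected set. If $\dim S=1$ this is true modulo the center of $H^+$, which acts trivially in the complementary series of $SL(2,\mathbb R)$. So the function vanishes on $\cO$. The jets of all $\pi(h)c$, $h\in\cO$, span a submodule as in (1). Hence $\ell=0$.
\end{proof}

\section{Square integrability of matrix coefficients}

A \emph{family of atoms} is a set of sections which is bounded in $C^m$ and supported in a fixed compact subset of $N$. Bounded subsets of $I$ refer to the $C^\infty$ topology. For $f\in\cC$, a set $\cB\subset\cC$ and a measure $\omega$ on $X$ put
\[
f_\cB(x)=\sup_{v\in\cB}|\la f,\pi(x)v\ra|,\qquad [\omega]=\sup_{x\in X}\omega\{x':d(x,x')\le1\}.
\]
A family of points of $X$ is \emph{sparse} if its counting measure has $[\omega]<\infty$.

\begin{lemma}\label{bessel}
Let $\cB$ be a family of atoms or a bounded subset of $I^l_\infty$. Then
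\[
\int_Xf_\cB^2\,d\omega\le C_\cB[\omega]\,\|f\|^2,\qquad f\in\cC .
\]
In particular $\|\sum t_i\pi(x_i)\phi_i\|^2\le C\sum|t_i|^2$ for sparse $(x_i)$ and $\phi_i\in\cB$. Moreover $C_c^\infty(N,V)$ is dense in $\cC$.
\end{lemma}

\begin{proof}
For atoms $\phi,\phi'$ and $r\le r'$, apply \eqref{coef} at $x'$ to $f=\pi(x)\phi$. With \eqref{dist} this gives
\[
|\la\pi(x)\phi,\pi(x')\phi'\ra|\le Ce^{-(\rho+s)d(x,x')}.
\]
Also
\[
\int_X e^{-(\rho+s)d(x,x')}r'^\rho\,d\omega(x')\le C[\omega]\,r^\rho\int_0^\infty t^{s-1}(1+t)^{-2s}dt .
\]
Schur's test gives $\|\int t(x)\pi(x)\phi_x\,d\omega\|^2\le C[\omega]\int|t|^2d\omega$ for every measurable choice $\phi_x\in\cB$. The claim for atoms follows by duality.

Let $v$ lie in a bounded subset of $I^j_\infty$, $j\ge0$. A dyadic partition of unity in $|y|$ and Taylor's formula at $\infty$ give
\[
v=\sum_{i\ge0}2^{-(\mu+j)i}\pi(a_{2^i})\phi_i
\]
with all $\phi_i$ in one family of atoms. For $j=0$ this proves the density. The image $\omega_i$ of $\omega$ under $(n,r)\mapsto(n,2^ir)$ has $[\omega_i]\le C2^{2\rho i}[\omega]$. As $\mu+l>\rho$, for $j=l$ the estimates for atoms can be summed over $i$.
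\end{proof}

We shall often use the following remark. Write $g\in H$ as $xk$ with $x=go\in NA$ and $k\in K$; then $k^{-1}\infty=g^{-1}\infty$. Suppose that $v$ stays bounded in $C^m$ and vanishes on a visual ball of fixed radius about $g^{-1}\infty$, or that $v$ stays bounded in $I$ and lies in $I^l_{g^{-1}\infty}$. Then $\pi(k)v$ stays in one set $\cB$ as in Lemma \ref{bessel}, so that
\begin{equation}\label{rot}
|\la f,\pi(g)v\ra|\le f_\cB(go).
\end{equation}
The image of the Haar measure of $\Gamma$ under $\gamma\mapsto\gamma o$ has $[\omega]<\infty$.

A unitary representation of $\Gamma$ is \emph{square integrable} if it is contained in a multiple of $L^2(\Gamma)$, and \emph{tempered} if it is weakly contained in $L^2(\Gamma)$. For non-elementary $\Gamma$ write
\[
\cC=\cC_\reg\oplus\cC_\sing,
\]
where $(\pi_\reg,\cC_\reg)$ is the largest square integrable subrepresentation of $\pi|_\Gamma$. Consider the Hardy type condition
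\begin{equation}\label{H}
\int_\Gamma\sup_{v\in\cB}|\la f,\pi(\gamma)v\ra|^2d\gamma<\infty\quad\text{for all bounded }\cB\subset I .
\end{equation}
Equivalently, $f_\cB(\gamma o)\in L^2(\Gamma)$ for all such $\cB$. It implies $f\in\cC_\reg$. Indeed $v\mapsto\la\pi(\cdot)v,f\ra$ is then a closed densely defined intertwining operator into $L^2(\Gamma)$, its kernel is orthogonal to $f$, and we take its polar decomposition.

The next lemma is used to construct cut-off functions.

\begin{lemma}\label{bumps}
Let $x_i=(n_i,r_i)$ be sparse with $r_1\ge r_2\ge\cdots$. Let $\psi\in C_c^\infty(N)$, $\psi_i=\psi\circ x_i^{-1}$, $0\le t_i\le1$ and $W_i=\sum_{j\le i}t_j\psi_j$. Then the functions $y\mapsto W_i(x_iy)-W_i(n_i)$ are bounded by $C_0\log(2+|y|)$, and each of their left invariant derivatives of positive order is bounded, uniformly in $i$ and $(t_j)$.
\end{lemma}

\begin{proof}
A point lies in the support of boundedly many $\psi_j$ with $r_j$ in a given dyadic interval. A derivative of degree $p\ge1$ of $\psi_j(x_iy)$ is $O((r_i/r_j)^p)$, and these bounds sum geometrically. The same holds for the bounds $|\psi_j(x_iy)-\psi_j(n_i)|\le Cr_i|y|/r_j$ in the range $r_j\ge r_i|y|$. There remain $O(\log(2+|y|))$ dyadic intervals.
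\end{proof}

\section{The branching of $(\pi_{\sigma,\mu},H)$ under the hull $H_1$}

In this section $H$ is connected and simple. Let $\cP_j$ be the $M_1$-module of polynomials on $\fn/\fn_1$ which are homogeneous of degree $j$ under the dilations $a_r$.

\begin{proposition}\label{hull}
Let $H_1\ne H$. For $\mu+j<\rho_1$ the principal series $(\pi_{\sigma\otimes\cP_j,\mu+j},H_1)$ is a complementary series, and
\[
\pi_{\sigma,\mu}|_{H_1}\cong\pi_{\sigma,\rho}|_{H_1}\oplus\bigoplus_{j\ge0,\ \mu+j<\rho_1}(\pi_{\sigma\otimes\cP_j,\mu+j},H_1).
\]
The first summand is induced from a unitary representation of $K_1$.
\end{proposition}

\begin{proof}
Put $\cI_j=\bigcap_{\zeta\in S_1}I^j_\zeta$. Use coordinates $n_1\exp Z$ on $N$, with $Z$ in an $M_1A$-invariant complement of $\fn_1$. Then $\cI_j$ is given by the vanishing of the Taylor terms in $Z$ of homogeneous degree less than $j$. Taking the term of degree $j$ identifies $\cI_j/\cI_{j+1}$ with the smooth principal series $I_{\sigma\otimes\cP_j,\mu+j}$ of $H_1$.

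Let $\mu+j<\rho_1$, $\deg D=j$ and $g\in C_c^\infty(N_1)$. By \eqref{gram} the vectors
\[
r^{-\mu-j}\int_{N_1}g(n)\pi(n,r)v_{D,c}\,dn
\]
stay bounded as $r\to0$, because $|n|^{-2\mu-2j}$ is locally integrable on $N_1$. By \eqref{moll} the functional $f\mapsto\int_{N_1}\la Df,gc\ra$ is therefore continuous on $\cC$. These functionals vanish on $\cI_{j+1}$ and separate the points of $\cI_j/\cI_{j+1}$. So orthogonal projection embeds $\cI_j/\cI_{j+1}$ continuously and densely in $\overline{\cI_j}\ominus\overline{\cI_{j+1}}$. The latter is thus the asserted complementary series.

Let $\Omega=S\setminus S_1$, and let $\cC(\Omega)$ be the closure of the smooth sections supported in $\Omega$. We claim that $\overline{\cI_j}=\cC(\Omega)$ if $\mu+j\ge\rho_1$. By a partition of unity and the action of $K_1$ it suffices to consider $f\in\cI_j$ with compact support in $N$. Let $\chi_r(Z)$ be the dilate by $a_r$ of a cut-off function equal to $1$ near $Z=0$. A partition of unity at scale $r$ writes $\chi_rf$ as a sum of $O(r^{-2\rho_1})$ terms $r^{\mu+j}\pi(n_i,r)\phi_i$, with uniformly sparse points and one family of atoms. By Lemma \ref{bessel}, $\chi_rf$ stays bounded in $\cC$ as $r\to0$. It tends to $0$ in $L^2(S)$, hence weakly in $\cC$. So $f$ is the weak limit of $(1-\chi_r)f\in\cC(\Omega)$.

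Finally, the nearest point projection $p:\Omega\to Y$ is $H_1$-equivariant. Multiplication by $\mathsf P(p(\zeta),\zeta)^s$, where $\mathsf P^{2\rho}$ is the Poisson kernel, intertwines $\pi_{\sigma,\mu}$ and $\pi_{\sigma,\rho}$ over $\Omega$ for the group $H_1$. Since $\cC\subset L^2(S)$, it defines a closed, densely defined, injective operator $\cC(\Omega)\to L^2(S)$ with dense range. Its polar decomposition gives a unitary equivalence. The map $p$ also makes $L^2(S)$ a system of imprimitivity over $Y=H_1/K_1$, which gives the last assertion.
\end{proof}

\begin{proposition}\label{elem}
If $\Gamma$ is elementary, then $\pi_{\sigma,\mu}|_\Gamma\cong\pi_{\sigma,\rho}|_\Gamma$.
\end{proposition}

\begin{proof}
Up to conjugacy $\Gamma$ lies in $K$, in the stabilizer of $\{0,\infty\}$, or in $P$. The first case is clear. In the second we use the last paragraph of the preceding proof, with $Y$ the geodesic from $0$ to $\infty$. Here $\cC(\Omega)=\cC$ by the density argument of Lemma \ref{bessel}, applied at both points. In the third case the identity map from $\cC$ to $L^2(N,V)$, defined on their intersection, is closed and has dense domain and range. It intertwines the two representations of $P$ up to a positive character, so its unitary factor intertwines them.
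\end{proof}

\section{Discrete summands in the restriction of $(\pi_{\sigma,\mu},H)$ to $\Gamma$}

For a measure $\nu$ on $N$ let $\cE(\nu)=\iint|y^{-1}z|^{-2\mu}d\nu(y)d\nu(z)$. The capacity $\capa(L)$ of a bounded Borel set $L$ is the supremum of $1/\cE(\nu)$ over the probability measures carried by $L$; it is $0$ for $L=\emptyset$. The \emph{conical limit set} $L_c$ of $\Gamma$ in $N$ consists of the $y$ such that, for some $\kappa$, we have $y\in B(n,\kappa r)$ for points $(n,r)\in\Gamma o$ with arbitrarily small $r$. Put
\[
\theta(n,r)=r^{-2\mu}\capa\big(L_c\cap B(n,r)\big).
\]
We call $L_c$ \emph{$\mu$-thick} if $\inf_X\theta>0$. We can now state the main theorem.

\begin{theorem}\label{main}
Let $H$ be a connected linear simple Lie group of real rank one and $\pi_{\sigma,\mu}$ an irreducible complementary series. Let $\Gamma$ be a non-elementary closed subgroup with hull $H_1$ and critical exponent $\delta$.

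\smallskip\noindent
A.) We have
\[
\pi_{\sigma,\mu}|_\Gamma\cong\pi_\reg\oplus\bigoplus_{j\ge0,\ \mu+j<\delta/2}\ \bigoplus_{\sigma'\in\widehat{M_1}}[\sigma\otimes\cP_j:\sigma']\;\tau_{\sigma',\mu+j}.
\]
Here $\tau_{\sigma',\mu+j}$ is the singular part of $(\pi_{\sigma',\mu+j},H_1)|_\Gamma$. These representations are irreducible, non-tempered and pairwise inequivalent.

\smallskip\noindent
B.) If $H_1\ne H$, then $\pi_\reg\cong\pi_{\sigma,\rho}|_\Gamma$. For discrete torsion free $\Gamma$ this is $\infty\cdot\ell^2(\Gamma)$.

\smallskip\noindent
C.) Let $H_1=H\ne\Gamma$, so that $\Gamma$ is discrete and $\Gamma_0$ is central and acts by a character $\chi$. If $L_c$ is $\mu$-thick, then $\pi_\reg=0$ and $\pi_{\sigma,\mu}|_\Gamma$ is irreducible. Otherwise $\pi_\reg\cong\infty\cdot\Ind_{\Gamma_0}^\Gamma\chi$.
\end{theorem}

If $H_1=H$, only $j=0$ contributes. If $\Gamma=H_1$, then $\delta=2\rho_1$ and the $\tau$'s are complementary series of $H_1$. For $\Gamma=SO_0(n-1,1;\mathbb F)$ and trivial $\sigma$, the summands of \cite[Theorem 5.1]{SZ} come from the invariants $|Z|^{2j}\in\cP_{2j}$.

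Parts A and B will be deduced from the following result. Part C is proved in \S6.

\begin{theorem}\label{dense}
Let $\Gamma$ be a Zariski dense closed subgroup of a rank one group $H$, and $\pi_{\sigma,\mu}$ a complementary series with $\sigma$ irreducible.
\begin{enumerate}
\item If $\delta\le2\mu$, the vectors satisfying \eqref{H} are dense in $\cC$. Thus $\cC_\sing=0$.
\item If $\delta>2\mu$, the representation $\tau_{\sigma,\mu}$ of $\Gamma$ on $\cC_\sing$ is non-zero, irreducible and non-tempered, and every $f\in\cC_\reg$ satisfies \eqref{H}.
\item The representations $\tau_{\sigma,\mu}$ are pairwise inequivalent.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of (1)]
As $\delta<2\rho$, the image of $\Gamma$ in the isometry group is discrete. Let $f_0$ be a smooth section supported in $B(0,R)$. Enumerate the points $x_i=(n_i,r_i)$ of $\Gamma o$ with $|n_i|\le2R$ and $r_i\le R$ in order of decreasing $r_i$. By Sullivan's shadow lemma \cite[Ch.~1]{Ro}, the Patterson--Sullivan measure is a finite measure $\mathfrak m$ such that, for some $\kappa$,
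\[
r_i^{2\mu}\le Cr_i^\delta\le C'\,\mathfrak m(B(n_i,\kappa r_i)).
\]
Use Lemma \ref{bumps} with $t_i=1$, $\psi\ge0$, and $\psi=1$ on $B(0,\kappa)$. For $0<\epsilon\le1$ put
\[
f_i=f_0e^{-\epsilon W_i},\qquad \beta_i=r_i^\mu e^{-\epsilon W_i(n_i)} .
\]
Since $\psi_ie^{-2\epsilon W_i}\le\int_{W_{i-1}}^{W_i}e^{-2\epsilon t}dt$ pointwise, we have
\[
\sum_i\beta_i^2\le C\sum_i\int\psi_ie^{-2\epsilon W_i}d\mathfrak m\le C/\epsilon .
\]
By Lemma \ref{bumps},
\[
f_{i-1}-f_i=f_0e^{-\epsilon W_i}(e^{\epsilon\psi_i}-1)=\epsilon\beta_i\,\pi(x_i)\phi_i
\]
with $\phi_i$ in a family of atoms independent of $\epsilon$. By Lemma \ref{bessel}, $f_i$ converges in $\cC$ to a vector $f$ with $\|f-f_0\|^2\le C\epsilon$. (If the sequence is finite, $f$ is its last term.)

We check \eqref{H} for $f$ when $C_0\epsilon<2s$. Since $|f|\le|f_i|$, Lemma \ref{bumps} gives $r_i^\mu|f(x_iy)|\le C\beta_i(2+|y|)^{C_0\epsilon}$. Hence $f_\cB(x_i)\le C\beta_i$ by \eqref{coef}. At the other points $x$ of $\Gamma o$, \eqref{coef} and \eqref{dist} give $f_\cB(x)\le Ce^{-(\rho+s)d(o,x)}$, since $f$ is bounded and supported in $B(0,R)$. Both bounds are square summable. As the vectors $f_0$ are dense, (1) follows.
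\end{proof}

Assume now $\delta>2\mu$. For the moment $\sigma$ may be reducible. We construct a transfer operator.

Fix $2\mu<\alpha<\delta$. By the Cartan decomposition and the compactness of $K\times K$, there are $R_i\to\infty$ and sets $\Sigma_i\subset\Gamma$ of Haar measure at least $R_i^\alpha$ whose elements have the form
\[
\gamma=b_\gamma a_{R_\gamma}b'_\gamma,\qquad R_i\le R_\gamma\le2R_i,
\]
where $b_\gamma\to b$ and $b'_\gamma\to b'$ uniformly on $\Sigma_i$ as $i\to\infty$. After left translation by a fixed element of $\Gamma$, the points $\xi=b\infty$ and $\eta=b'^{-1}0$ are distinct. After conjugation by $K$ we have $\eta=\infty$.

Choose small round open balls $U^+\ni\xi$, $U^-\ni\eta$ and $U\supset\overline{U^-}$ in $S$ with $\overline U\cap\overline{U^+}=\emptyset$. For large $i$ each $\gamma\in\Sigma_i$ contracts $S\setminus U^-$ into $U^+$. Let $F\subset\Sigma_i$ be maximal such that each of the two families
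\begin{equation}\label{pp}
\gamma(S\setminus U^-)\subset U^+,\qquad\gamma^{-1}(S\setminus U^+)\subset U^-\qquad(\gamma\in F)
\end{equation}
is pairwise disjoint. It is finite, since for fixed $i$ the volumes of these sets are bounded below.

A ray from $o$ to a point of $\gamma(S\setminus U^-)$ passes within bounded distance of $\gamma o$, and $d(o,\gamma o)=\log R_i+O(1)$. So if the first sets for $\gamma_1,\gamma_2\in\Sigma_i$ meet, then $d(\gamma_1o,\gamma_2o)$ is bounded. The same holds for the second sets and the inverses. Hence $\Sigma_i\subset F\Delta\cup\Delta F$ for a fixed compact $\Delta\subset\Gamma$, and $|F|\ge C^{-1}R_i^\alpha$ by unimodularity. Put
\[
p_\gamma=R_\gamma^\mu/|F|,\qquad T=\sum_{\gamma\in F}p_\gamma\pi(\gamma),\qquad q^2=\sum_{\gamma\in F}p_\gamma^2\le CR_i^{2\mu-\alpha}.
\]
Thus $q\to0$ as $i\to\infty$.

Since $\gamma^{-1}\overline U\subset U^-$, the operator $T$ also acts on the space $C^m(\overline U)$ of sections over $\overline U$. We have $R^\mu\pi(a_R)w(y)=w(a_R^{-1}y)$. On compact subsets of $N$ this differs from the constant $w(0)$ by $O(R^{-1}\|w\|_{C^m})$ in the $C^m$ norm. Therefore, as $i\to\infty$, $T$ converges in operator norm on $C^m(\overline U)$ to
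\[
T_\infty v=\pi(b)c_v,\qquad c_v=(\pi(b')v)(0)\in V .
\]
The operator $T_\infty$ has finite rank, and its kernel is $\{v:v(\eta)=0\}$. Non-zero elements of its range vanish nowhere, so it is injective on its range and has a non-zero eigenvalue $\lambda_\infty$. By perturbation of isolated eigenvalues of finite multiplicity, $T$ has an eigenvalue $\lambda$ on $C^m(\overline U)$ which tends to $\lambda_\infty$. We fix $i$ so large that
\[
|\lambda|>q,\qquad|\lambda|>\|T-T_\infty\| .
\]
By the second inequality, no eigenfunction for $\lambda$ vanishes at $\eta$.

Let $E=\{u\in\cC:Tu=\lambda u\}$. Fix $\chi_U\in C_c^\infty(U)$ equal to $1$ near $\overline{U^-}$.

\begin{lemma}\label{eigen}
Every $u\in E$ is smooth off $\overline{U^+}$, and restriction is a bijection from $E$ onto the $\lambda$-eigenspace in $C^m(\overline U)$. In particular $E\ne0$, and $u(\eta)\ne0$ for $0\neq u\in E$. With $v=\chi_Uu$, the section $\phi=(T-\lambda)v$ vanishes near $\overline{U^-}$ and
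\begin{equation}\label{series}
u=v+\sum_{j\ge0}\lambda^{-j-1}T^j\phi .
\end{equation}
\end{lemma}

\begin{proof}
For the words $w$ of length $j$ in $F$, the sets $w(S\setminus U^-)$ are disjoint, and each has the same positive visual measure as seen from $wo$. So the points $wo$ are sparse, uniformly in $j$. Also $w^{-1}\infty\in U^-$. By \eqref{rot} and Lemma \ref{bessel},
\begin{equation}\label{Tj}
\|T^j\phi\|\le C_\phi q^j\quad\text{if $\phi\in C^m$ vanishes near }\overline{U^-}.
\end{equation}
Symmetrically, $\|T^{*j}\phi\|\le C_\phi q^j$ if $\phi$ vanishes near $\overline{U^+}$. For such $\phi$ and $u\in E$ we get $\la u,\phi\ra=\lambda^{-j}\la u,T^{*j}\phi\ra\to0$. So the distribution $\Lambda u$ is supported in $\overline{U^+}$. Since the kernel of $\Lambda^{-1}$ is smooth off the diagonal, $u$ is smooth elsewhere.

Suppose that $u\in E$ vanishes on $U^-$. The sections $\pi(\gamma)u$, $\gamma\in F$, have disjoint supports. Their $L^2(S)$ norms are at most that of $u$, since $\gamma$ contracts $S\setminus U^-$ and $\mu<\rho$. Hence $|\lambda|\,\|u\|_{L^2}\le q\|u\|_{L^2}$, and $u=0$.

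Conversely let $v_0\in C^m(\overline U)$ be an eigenfunction and $v=\chi_Uv_0$. Then $\phi=(T-\lambda)v$ vanishes near $\overline{U^-}$. By \eqref{Tj} the right side of \eqref{series} converges in $\cC$, and it lies in $E$ by telescoping. It agrees with $v_0$ on $U^-$, hence on $\overline U$ by the eigenvalue equation. Together with injectivity this proves the lemma.
\end{proof}

For $O\subset S$ put $\Gamma(O)=\{\gamma\in\Gamma:\gamma^{-1}\infty\in O\}$, so that $\Gamma(O)w=\Gamma(w^{-1}O)$. In the right regular representation $T$ becomes $\widetilde Th(\gamma)=\sum_{w\in F}p_wh(\gamma w)$. The second family in \eqref{pp} and the Cauchy--Schwarz inequality give
\begin{equation}\label{Treg}
\|\widetilde Th\|_{L^2(\Gamma(U^-))}\le q\,\|h\|_{L^2(\Gamma(U^-))}.
\end{equation}
If $h$ vanishes on $\Gamma(U^-)$, the first family gives $\|\widetilde Th\|=q\|h\|$. So $\widetilde T$ is block triangular with diagonal blocks of norm at most $q$, and its spectral radius is at most $q$. Thus $\lambda$ is not an eigenvalue of $T$ in any tempered representation. In particular
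\begin{equation}\label{Esing}
0\ne E\subset\cC_\sing,\quad\text{and $\cC_\sing$ is not tempered.}
\end{equation}

\begin{proposition}\label{hardy}
Let $\cK\subset\cC$ be a closed $\Gamma$-invariant subspace containing a vector $u\in E$ such that $c_u$ is $M$-cyclic. Then every $f\in\cK^\perp$ satisfies \eqref{H}.
\end{proposition}

\begin{proof}
Call $v\in I$ \emph{good at} $\zeta$ if $\la f,\pi(\cdot)v\ra\in L^2(\Gamma(O))$ for some neighborhood $O$ of $\zeta$. The sections good at $\zeta$ form a vector space. If $v$ is good at $\zeta$ and $\gamma\in\Gamma$, then $\pi(\gamma)v$ is good at $\gamma\zeta$.

Let $v$ and $\phi$ be as in \eqref{series}. By \eqref{rot}, $h=\la f,\pi(\cdot)\phi\ra$ lies in $L^2(\Gamma(U^-))$. Since $f\perp\pi(\Gamma)u$,
\[
\la f,\pi(\cdot)v\ra=-\sum_{j\ge0}\bar\lambda^{-j-1}\widetilde T^jh .
\]
By \eqref{Treg} the series converges in $L^2(\Gamma(U^-))$. So $v$ is good at every point of $U^-$.

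Now let $\zeta\in S$ be arbitrary. Take $\gamma\in\Gamma$ with $\gamma\xi\ne\zeta$, and a sequence $\gamma_k\in\Sigma_k$. Then $(\gamma\gamma_k)^{-1}\zeta\to\eta$. Hence $R_{\gamma_k}^\mu\pi(\gamma\gamma_k)v$ is good at $\zeta$ for large $k$. Its jet at $\zeta$ converges to that of $\pi(\gamma b)c_u$. As $J_\zeta$ is finite dimensional, Lemma \ref{jets}(2) shows that every jet at $\zeta$ is the jet of a section good at $\zeta$.

Choose such sections $v_1,\dots,v_d$ giving a basis of $J_\zeta$. For a small neighborhood $O$ of $\zeta$ they give a basis at each point of $\overline O$, and all $\la f,\pi(\cdot)v_k\ra$ lie in $L^2(\Gamma(O))$. For $w\in\cB$ and $\gamma\in\Gamma(O)$ we can write $w=\sum t_kv_k+w'$, with bounded $t_k$ and $w'\in I^l_{\gamma^{-1}\infty}$. By \eqref{rot},
\[
\sup_{w\in\cB}|\la f,\pi(\gamma)w\ra|\le C\sum_k|\la f,\pi(\gamma)v_k\ra|+f_{\cB'}(\gamma o),\qquad\gamma\in\Gamma(O),
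\]
with $\cB'$ bounded in $I^l_\infty$. The right side is square integrable by Lemma \ref{bessel}. Finitely many sets $O$ cover $S$, so \eqref{H} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}, (2) and (3)]
Let $\sigma$ be irreducible. By Lemma \ref{eigen}, $c_u$ is cyclic for all $0\neq u\in E$. Suppose that $\cC_\sing=\cK_1\oplus\cK_2$ with orthogonal invariant subspaces. The projections commute with $T$. So by \eqref{Esing} one of the subspaces, say $\cK_1$, contains a non-zero vector of $E$. By Proposition \ref{hardy}, $\cK_2\subset\cC_\reg$, so $\cK_2=0$. The same proposition with $\cK=\cC_\sing$ gives \eqref{H} on $\cC_\reg$. This proves (2).

Suppose that $\Theta$ is a unitary equivalence from $\tau_{\sigma,\mu}$ to $\tau_{\sigma',\mu'}$. If $\mu'>\mu$, the operator $\sum p_\gamma\pi_{\sigma',\mu'}(\gamma)$ has norm $O(R_i^{\mu-\mu'})$ on $C^m(\overline U)$. This is less than $|\lambda|$ for large $i$. The smoothness and injectivity arguments of Lemma \ref{eigen} use only \eqref{pp}, the contraction property and $|\lambda|>q$. They show that $\lambda$ is not an eigenvalue in $\pi_{\sigma',\mu'}$, contrary to $\Theta E\ne0$. By symmetry $\mu=\mu'$.

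If $\sigma\not\cong\sigma'$, carry out the construction for $\sigma\oplus\sigma'$. The eigenspace is a non-zero sum $E\oplus E'$, and $\Theta E=E'$. For $0\ne u\in E$ the graph $\cK$ of $\Theta$ contains $(u,\Theta u)$, and $(c_u,c_{\Theta u})$ is cyclic. By Proposition \ref{hardy} the vector $(u,-\Theta u)\in\cK^\perp$ lies in the regular part. This contradicts \eqref{Esing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, A and B]
For $H_1=H$, part A is Theorem \ref{dense}. Otherwise we use Proposition \ref{hull}. Its first summand $\Pi=\Ind_{K_1}^{H_1}W$ is square integrable for $H_1$, hence for $\Gamma$. Since $\Gamma$ is Zariski dense in $H_1$ and $\delta\le2\rho_1$, applying Theorem \ref{dense} to the other summands gives A.

For $\Gamma=H_1$ this also gives B. Let $\Gamma\ne H_1$, and let $Y_0$ be a measurable fundamental domain for $\Gamma/\Gamma_0$ on $Y$. As $\Gamma_0$ commutes with $H_1^+$,
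\[
\Pi|_\Gamma\cong\Ind_{\Gamma_0}^\Gamma(L^2(Y_0)\otimes W)\cong\infty\cdot\Ind_{\Gamma_0}^\Gamma W .
\]
The representation $\pi_\reg$ embeds in a multiple of $L^2(\Gamma)=\Ind_{\Gamma_0}^\Gamma L^2(\Gamma_0)$. Its $\Gamma_0$-types form a $\Gamma$-stable set and occur in $W$, since $\pi_{\sigma,\mu}$ and $\pi_{\sigma,\rho}$ agree on $K$. So $\pi_\reg$ embeds in $\Pi|_\Gamma$. It also contains $\Pi|_\Gamma$, and hence the two are equivalent.
\end{proof}

\section{Explicit realization on the limit set. The multiplicity of the regular representation}

In this section $H$ is connected and simple, $\Gamma$ is discrete and Zariski dense, and $\sigma$ is irreducible. Let $\nu$ be a measure on $N$ with bounded support and $\cE(\nu)<\infty$, and let $g:N\to V$ be a bounded Borel function. Letting $r\to0$ in \eqref{moll} and \eqref{gram} with $D=1$, we obtain $u_{g\nu}\in\cC$ with
\[
\la f,u_{g\nu}\ra=\int\la f,g\ra\,d\nu\quad(f\in I),\qquad\|u_{g\nu}\|^2\le C\|g\|_\infty^2\cE(\nu).
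\]

\begin{theorem}\label{real}
The space $\cC_\sing$ is the closed span of the vectors $u_{g\nu}$ with $\nu$ carried by $L_c$.
\end{theorem}

\begin{proof}
We first show $u_{g\nu}\in\cC_\sing$. By approximation we may assume that $g=c$ is constant and that one $\kappa$ in the definition of $L_c$ serves for $\nu$-almost all points. Let $x_i=(n_i,r_i)$ enumerate $\Gamma o$. For $\epsilon>0$ write $\nu=\sum_{r_i<\epsilon}\nu_i$ with $\nu_i$ carried by $B(n_i,\kappa r_i)$, and put
\[
t_i=r_i^{-\mu}\nu_i(N),\qquad u_\epsilon=\sum t_i\pi(x_i)v_{1,c}.
\]
By \eqref{gram}, both $\|u_\epsilon\|^2$ and $\sum t_i^2$ are at most
\[
C\sum_{i,j}\nu_i(N)\nu_j(N)(r_i+r_j+|n_i^{-1}n_j|)^{-2\mu}\le C'\cE(\nu).
\]
By \eqref{moll}, $u_\epsilon\to u_{c\nu}$ weakly. If $f$ satisfies \eqref{H}, then
\[
|\la f,u_\epsilon\ra|^2\le C\sum_{r_i<\epsilon}|\la f,\pi(x_i)v_{1,c}\ra|^2\to0 .
\]
Such $f$ are dense in $\cC_\reg$ by Theorem \ref{dense}. So $u_{c\nu}\in\cC_\sing$.

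The closed span is $\Gamma$-invariant. Indeed $\pi(\gamma)u_{g\nu}$ has the same form if $\gamma^{-1}\infty$ is not in the support of $\nu$, and the general case follows by approximation. If $\delta>2\mu$, the span is non-zero by Frostman's lemma, since $L_c$ has Hausdorff dimension $\delta$ in the visual metric \cite{BJ,Pa}. Theorem \ref{dense} completes the proof.
\end{proof}

Let $Q$ be the orthogonal projection onto $\cC_\sing$. Fix $f_0\in C_c^\infty(B(0,1),V)$ with $\|f_0\|=1$.

\begin{lemma}\label{small}
We have $\|Q\pi(x)f_0\|^2\le C_1\theta(x)$, with $C_1$ independent of $x$ and $\Gamma$.
\end{lemma}

\begin{proof}
Conjugating $\Gamma$, we may take $x=o$. By Theorem \ref{real} we may assume $\theta(o)>0$. For each $r=1,\frac12,\frac14,\dots$ take a maximal $r$-separated subset of $B(0,1)$. This gives a sparse sequence $x_i=(n_i,r_i)$; put $B_i=B(n_i,3r_i)$. For $y,z\in B(0,1)$ we have $\sum r_i^{-2\mu}1_{B_i}(y)1_{B_i}(z)\asymp|y^{-1}z|^{-2\mu}$. So $\cE(\nu)\asymp\sum r_i^{-2\mu}\nu(B_i)^2$ for measures on $B(0,1)$.

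As $\nu$ runs over the probability measures of finite energy on $L_c\cap B(0,1)$, the sequences $(r_i^{-\mu}\nu(B_i))$ form a convex subset of $\ell^2$. Let $\beta$ be the element of least norm in its closure. Then $\beta_i\ge0$, $\|\beta\|^{-2}\le C\theta(o)$, and
\[
\sum_i\beta_ir_i^{-\mu}\nu(B_i)\ge\|\beta\|^2
\]
for each such $\nu$. Put $t_i=\min(1,\beta_ir_i^{-\mu}\|\beta\|^{-2})$. Applying the inequality to normalized restrictions of $\nu$, we see that $\sum t_i1_{B_i}\ge1$ $\nu$-almost everywhere.

Form $W_i$ as in Lemma \ref{bumps}, with $\psi\ge0$ and $\psi=1$ on $B(0,3)$. Let $\Phi$ be smooth with $\Phi(0)=1$ and $\Phi=0$ on $[1,\infty)$, and put $f_i=f_0\Phi(W_i)$. By Lemma \ref{bumps},
\[
f_i-f_{i-1}=t_i\psi_if_0\int_0^1\Phi'(W_{i-1}+t\,t_i\psi_i)\,dt=t_ir_i^\mu\pi(x_i)\phi_i
\]
with $\phi_i$ in a fixed family of atoms. So $f_i\to f$ in $\cC$, and $\|f-f_0\|^2\le C\sum t_i^2r_i^{2\mu}\le C_1\theta(o)$. By dominated convergence $\la f,u_{g\nu}\ra=\lim\int\la f_i,g\ra d\nu=0$ for all $\nu$ as in Theorem \ref{real}. Hence $Qf=0$.
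\end{proof}

We need one more estimate, which does not involve $\Gamma$.

\begin{lemma}\label{max}
Let $u\in\cC$ and let $\cB\subset I$ be bounded. There are finitely many $K$-finite vectors $v_k$ and a function $u^\#\in L^2(N)$ such that for all $(n,r)$ and $j\ge0$
\[
2^{-\rho j}u_\cB(n,2^jr)\le C\sum_k|\la u,\pi(n,r)v_k\ra|+r^\rho\inf_{B(n,r)}u^\# .
\]
\end{lemma}

\begin{proof}
Let $l'=\lceil s\rceil$. We first show that for $\cB$ bounded in $I^{l'}_\infty$ there is $u^\#\in L^2(N)$ with
\begin{equation}\label{sharp}
u_\cB(n,r)\le r^\rho\inf_{B(n,r)}u^\# .
\end{equation}
If $\cB\subset I^l_\infty$, take $u^\#(y)^2=C\int_0^\infty u_{\cB'}(y,t)^2t^{-2\rho-1}dt$, where $\cB'$ is the union of the translates of $\cB$ by a large compact subset of $NA$. Then \eqref{sharp} holds, and $u^\#\in L^2$ by Lemma \ref{bessel}.

It remains to treat, for integer $s$, a basis of $I^s_\infty/I^{s+1}_\infty$. The map sending $g\in C_c^\infty(N,V)$ to the jet of $\Lambda^{-1}g$ at $\infty$ is $P$-equivariant. It is onto by Lemma \ref{jets}(1), as $\mathsf k\neq0$ and $\sigma$ is irreducible. By $NA$-equivariance its component of weight $r^{\mu+j}$ is given by moments of $g$ of degree $j$. The functions $D^t\varphi\cdot c$ with $\deg D=s$ have vanishing lower moments, and their linear combinations have arbitrary moments of degree $s$. So the basis can be chosen among the corresponding $v_{D,c}$.

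For such $D$, the operator $D\Lambda^{-1}D^t$ is convolution with a homogeneous distribution of degree $-2\rho$ which is smooth off the origin. It is therefore bounded on $L^2(N)$ \cite{KnSt}, \cite[\S1]{Fo}. As $|(u,D^tg)|^2\le\|u\|^2(D\Lambda^{-1}D^tg,g)$, we get $Du\in L^2(N)$. By \eqref{moll}, a multiple of the Hardy--Littlewood maximal function of $|Du|$ serves as $u^\#$ for $v_{D,c}$. This proves \eqref{sharp}.

Now choose $K$-finite $v_k$ representing a basis of $A$-eigenvectors of $I/I^{l'}_\infty$. Then $\pi(a_2)v_k=2^{\mu_k}v_k+w_k$ with $\mu_k<\rho$ and $w_k\in I^{l'}_\infty$. By \eqref{sharp} the numbers $\beta_j=2^{-\rho j}|\la u,\pi(n,2^jr)v_k\ra|$ satisfy
\[
\beta_{j+1}\le2^{\mu_k-\rho}\beta_j+r^\rho\inf_{B(n,r)}u^\# .
\]
So $\beta_j\le\beta_0+Cr^\rho\inf_{B(n,r)}u^\#$. Every element of a bounded set $\cB\subset I$ is a bounded combination of the $v_k$ plus a bounded element of $I^{l'}_\infty$. The lemma follows.
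\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, C]
Let $B$ be a ball and $\cN_r$ a maximal $3r$-separated subset of $B$. Suppose that $\theta(n,r)\ge\epsilon$ for all $n$ in a subset $\cN'\subset\cN_r$. Choose probability measures $\nu_n$ on $L_c\cap B(n,r)$ with $\cE(\nu_n)\le2r^{-2\mu}/\epsilon$. The mixed terms of the following energy are bounded by a convergent integral over $B\times B$, so for small $r$
\begin{equation}\label{avg}
\cE\Big(r^{2\rho}\sum_{n\in\cN'}\nu_n\Big)\le C_B(1+r^{2s}/\epsilon).
\end{equation}

Let $L_c$ be $\mu$-thick. Then we can take $\cN'=\cN_r$ with $\epsilon$ fixed. Partition $B$ into cells $B^n\subset B(n,3r)$. The measures $\nu^r=\sum|B^n|\nu_n$ have bounded energy, and converge weakly to Haar measure on $B$ as $r\to0$. So $u_{g\nu^r}\to\Lambda^{-1}g$ weakly for $g\in C_c^\infty(B,V)$. As $B$ varies, these vectors are dense in $\cC$. By Theorem \ref{real}, $\cC_\sing=\cC$, and this is irreducible by Theorem \ref{dense}.

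Now suppose that $L_c$ is not $\mu$-thick. After conjugating $\Gamma$, the number $\theta(o)$ is as small as we like. Take $B=B(0,\frac12)$ and $\epsilon=1/(2C_1)$. For small $r$, at least half of the $n\in\cN_r$ have $\theta(n,r)<\epsilon$, since otherwise \eqref{avg} would give a lower bound for $\theta(o)$ independent of $\Gamma$. By Lemma \ref{small},
\begin{equation}\label{lower}
\liminf_{r\to0}\ r^{2\rho}\sum_{n\in\cN_r}\|(1-Q)\pi(n,r)f_0\|^2>0 .
\end{equation}

By Zariski density, all non-trivial conjugacy classes of $\Gamma/\Gamma_0$ are infinite. So $\Ind_{\Gamma_0}^\Gamma\chi$ generates a factor of type $\mathrm{II}_1$. Thus $\pi_\reg$ is either an infinite multiple of it or is contained in a finite multiple. In the second case there are finitely many $u_i\in\cC$ with
\[
\|(1-Q)w\|^2=\sum_i\sum_{\gamma\in\Gamma}|\la u_i,\pi(\gamma)w\ra|^2,\qquad w\in\cC .
\]
We contradict \eqref{lower} by showing that, for $u=u_i$ and $r=2^{-j}\to0$,
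\begin{equation}\label{zero}
r^{2\rho}\sum_{\gamma\in\Gamma}\sum_{n\in\cN_r}|\la u,\pi(\gamma)\pi(n,r)f_0\ra|^2\longrightarrow0 .
\end{equation}

The Hopf--Tsuji--Sullivan theorem \cite[Th\'eor\`eme 1.7]{Ro} says that $L_c$ has full Lebesgue measure if the series
\[
G(x)=\sum_{\gamma\in\Gamma}e^{-2\rho d(x,\gamma o)}
\]
diverges. Since $L_c$ is not $\mu$-thick, the series converges. By invariance $G$ is bounded within distance $1$ of $\Gamma o$. Its terms are comparable to the Green function of $X$ at distance at least $1$. The maximum principle, applied to finite sums of Green functions, shows that $G$ is bounded on $X$.

Consider first the terms of \eqref{zero} with $\gamma^{-1}\infty\notin B(n,2r)$. By \eqref{rot}, their sum over all $r=2^{-j}$ is at most $\int u_\cB^2\,d\omega$. Here $\cB$ is a family of atoms, and $\omega$ puts mass $r^{2\rho}$ at $\gamma\cdot(n,r)$ for each $\gamma,r,n$. Since $r\asymp e^{-d(o,(n,r))}$ and the points $(n,r)$ are sparse, $[\omega]\le C\sup G$. By Lemma \ref{bessel} the sum is finite. So this part of \eqref{zero} tends to $0$.

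For given $\gamma$ and $r=2^{-j}$ there are boundedly many $n\in\cN_r$ with $\gamma^{-1}\infty\in B(n,2r)$. For these, $(n,r)$ is within bounded distance of the point at distance $j\log2$ from $o$ on the ray to $\gamma^{-1}\infty$. Write $\gamma o=(n_\gamma,r_\gamma)$. Then $\gamma\cdot(n,r)$ is within bounded distance of $(n_\gamma,2^jr_\gamma)$. So the rest of \eqref{zero} is at most
\[
C\sum_{\gamma\in\Gamma}2^{-2\rho j}u_\cB(n_\gamma,2^jr_\gamma)^2
\]
for a bounded $\cB\subset I$. Each term tends to $0$ as $j\to\infty$. It therefore suffices to show that the majorant of Lemma \ref{max} is square summable over $\Gamma o$.

For its first term this holds because the $v_k$ are $K$-finite and all coefficients of $u$ lie in $\ell^2(\Gamma)$. For the second put $B_\gamma=B(n_\gamma,r_\gamma)$. By \eqref{dist}, for every ball $B(n,R)$,
\[
\sum_{B_\gamma\subset B(n,R)}r_\gamma^{2\rho}\le CR^{2\rho}G(n,R)\le C'R^{2\rho}.
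\]
By the Vitali covering lemma, the sum of $r_\gamma^{2\rho}$ over the $B_\gamma$ contained in $\{u^\#>t\}$ is at most $C|\{u^\#>t\}|$. Integrating against $t\,dt$ gives
\[
\sum_\gamma r_\gamma^{2\rho}\big(\inf_{B_\gamma}u^\#\big)^2\le C\|u^\#\|_{L^2}^2 .
\]
Dominated convergence now proves \eqref{zero}. Hence $\pi_\reg\cong\infty\cdot\Ind_{\Gamma_0}^\Gamma\chi$.
\end{proof}

\end{document}
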